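# Optimal Integrability in the Homogenization of High Contrast Systems and Application to Elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the moment conditions under which stationary ergodic elliptic systems homogenize. Let the coefficients have $p$ moments and their inverses $q$ moments. For two or more equations in dimension $d$, every such medium homogenizes if and only if $1/p+1/q\le 2/(d-1)$ and $(d,p,q)\neq(3,1,\infty)$. In the exceptional case $L\log L$ integrability is sufficient, and $L\log^\sigma L$ is not for any $\sigma<1$. Beyond the threshold we construct media all of whose large scale limits are non-local. They can be chosen either periodic or locally uniformly elliptic. The construction uses thin stiff fibres, driven by levers which turn a microscopic strain into a large displacement. The same mechanism gives a periodic three-dimensional elastic composite of finite mean stiffness whose Dirichlet apparent stiffness does not converge to the value given by the cell formula.

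## 1 Introduction

Consider a medium filling $\mathbb R^d$, $d\ge2$, whose state is a field with $m$ components. Its response at $y$ is a symmetric positive definite operator $A(y)$ on $m\times d$ matrices, with smallest and largest eigenvalues $\mu(y)$ and $\Lambda(y)$. The field $A$ is measurable, stationary and ergodic, on a complete probability space. Periodic fields are included by means of a uniform random shift. We assume that, for some $p,q\in[1,\infty]$,
$$
\Lambda(0)\in L^p(\mathbb P),\qquad \mu(0)^{-1}\in L^q(\mathbb P). \tag{1.1}
$$
For a bounded Lipschitz domain $U$ and $u\in W^{1,1}(U)^m$, set
$$
F_\varepsilon(u)=\int_U A(x/\varepsilon)\nabla u:\nabla u\,dx,
$$
and extend $F_\varepsilon$ by $+\infty$ to $L^1(U)^m$. The expected effective tensor is given by the cell formula
$$
\bar A\xi:\xi=\min_{\Psi\in\mathcal V}\mathbb E\big[A(\xi+\Psi):(\xi+\Psi)\big], \tag{1.2}
$$
where $\mathcal V$ is the space of stationary gradient fields with mean zero and finite mean energy. We say that $A$ *homogenizes* if, almost surely and for every $U$, the functionals $F_\varepsilon$ $\Gamma$-converge in $L^1$ to $\int_U\bar A\nabla u:\nabla u$, with domain $H^1(U)^m$, both without boundary conditions and with any Lipschitz Dirichlet datum. The question is for which $p$ and $q$ this follows from (1.1).

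The case $p=q=\infty$ is classical [12]. For a single equation, truncation shows that first moments are enough. This goes back to the theorem of Carbone & Sbordone [7] on equi-integrable coefficients. It extends to systems whose energy is essentially preserved by truncation, see Ruf & Ruf [14] and Ruf & Schäffner [15].

For general systems, the known results require more. Ruf & Schäffner [15] treat convex energies which are coercive with an exponent larger than $d-1$, a condition that quadratic energies satisfy only in the plane. Briane & Casado-Díaz [5] proved that limits of equi-coercive systems are local if the coefficients are bounded in $L^p$ with $p>(d-1)/2$. Bella, Fehrman & Otto [2] obtained a Liouville theorem when $1/p+1/q\le2/d$. The condition $1/p+1/q<2/(d-1)$ appears in the work of Bella & Schäffner [3] on the boundedness of scalar solutions, for which examples with a singular line [11] provide an obstruction.

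In the other direction, Fenchenko & Khruslov [9] discovered that highly conducting fibres of small capacity produce non-local limits; see also [4], and [6] for elasticity. In these examples the microstructure changes with $\varepsilon$ and the coefficients are not equi-integrable. By the ergodic theorem, they cannot be of the form $A(x/\varepsilon)$ with $\mathbb E\Lambda<\infty$. To our knowledge, it has remained open whether a system with finite first moments can fail to homogenize.

We show that it can, and we find the exact range of exponents. The reason is that a system, unlike a single equation, can act as a lever, as in De Giorgi's example [8] of an unbounded solution. A chain of levers converts an internal strain into an arbitrarily large displacement. A fibre of very small total stiffness is then enough to carry this strain over macroscopic distances.

The results are stated in Section 2. In Section 3 we construct the non-local media and deduce their properties from an estimate between neighbouring cells. Section 4 deals with elasticity. The homogenization theorem is proved in Section 5, and the estimate between cells in Section 6. Two technical lemmas are left to Appendix A.

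## 2 Main homogenization and non-locality results

We begin with the sufficient condition.

**Theorem 1.** *Assume (1.1) with*
$$
\frac1p+\frac1q\le\frac2{d-1}. \tag{2.1}
$$
*If $(d,p,q)=(3,1,\infty)$, assume in addition that $\mathbb E[\Lambda\log(e+\Lambda)]<\infty$. Then $A$ homogenizes. When $m=d$ and $q=\infty$, the same is true for elasticity tensors, with $\mu$ computed on symmetric matrices.*

The proof is given in Section 5. It relies on the selection of good spheres used in [3,5,15]. What it adds is the case of equality in (2.1), including the logarithmic one. Our main result is the converse.

**Theorem 2.** *Let $d\ge3$, $m\ge2$, $U=(0,1)^d$ and $u_*(x)=(x_1,0,\dots,0)$. Suppose that either*

*(I) $1/p+1/q>2/(d-1)$, or*

*(II) $(d,p,q)=(3,1,\infty)$, and $\sigma\in(0,1)$ is given.*

*There is a constant $C_0$ with the following property. For every $M>0$ there is a stationary ergodic field $A$ satisfying (1.1), and in case (II) also $\mathbb E[\Lambda\log^\sigma(e+\Lambda)]<\infty$, such that almost surely, along every sequence $\varepsilon\to0$:*

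*(a) there are $u_\varepsilon\to u_*$ in $L^1(U)^m$ with $\limsup F_\varepsilon(u_\varepsilon)\le C_0$;*

*(b) if $u_\varepsilon\to u$ in $L^1(U)^m$ and $u\in H^1(U)^m$, then*
$$
\liminf F_\varepsilon(u_\varepsilon)\ge M\min_{t\in\mathbb R}\int_U|\partial_1u^1-t|^2\,dx;
$$

*(c) if $u_\varepsilon=u_*$ on $\partial U$, then $\liminf F_\varepsilon(u_\varepsilon)\ge M$.*

*The field can be chosen periodic. It can also be chosen so that, almost surely, $A$ and $A^{-1}$ are bounded on bounded sets.*

This is proved in Section 3. The two theorems together answer the question raised above.

**Corollary 1.** *Let $d\ge2$ and $m\ge2$. All stationary ergodic fields satisfying (1.1) homogenize if and only if (2.1) holds and $(d,p,q)\ne(3,1,\infty)$. Otherwise there is such a field for which no subsequential $\Gamma$-limit on the unit cube has the form $\int A^*(x)\nabla u:\nabla u\,dx$.*

*Proof.* Sufficiency is Theorem 1, which covers all exponents when $d=2$. For necessity, take $M>C_0$ in Theorem 2, and let $F$ be a subsequential $\Gamma$-limit. The gradient of $\tilde u=(|x_1-\frac12|,0,\dots,0)$ equals $\pm\nabla u_*$ almost everywhere. A functional of the stated form therefore takes the same value at $\tilde u$ and at $u_*$. However, $F(u_*)\le C_0<M\le F(\tilde u)$. ∎

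**Remark 1.** For the locally uniformly elliptic field, the energy space is $H^1(U)^m$ for every $\varepsilon$. The failure is thus not caused by a Lavrentiev gap [17] at fixed $\varepsilon$.

**Remark 2.** Take $q=\infty$ and fix a realization of that field. The coefficients $A(\cdot/\varepsilon)$ are equi-coercive, and their $p$-th powers are equi-integrable. Hence the theorem of [7] does not extend to systems when $d\ge3$, and the exponent $(d-1)/2$ of [5] cannot be lowered. Case (II) also shows that the coercivity exponent in [15] cannot be taken equal to $d-1$ when $d=3$.

## 3 Estimates on a network of thin stiff fibres and macroscopic consequences

We take $m=2$. Further components can be given the energy density $\alpha|\nabla u^i|^2$, with $\alpha$ defined below. The medium will depend on a function $K$ and a stiffness parameter $T\ge1$. Constants denoted by $C$ are independent of $K$, $T$ and $\varepsilon$.

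### 3.1 The medium

We first choose sequences $\alpha_k\le1\le\beta_k$ and $f_k>0$, for $k\ge1$. They represent the soft modulus, the stiff modulus and the amplitude of the levers at scale $2^{-k}$.

In case (I), pick $a_0,b_0\ge0$ with $a_0+b_0>2$, $a_0q<d-1$ and $b_0p<d-1$. Here $a_0=0$ if $q=\infty$, and $b_0=0$ if $p=\infty$. Set
$$
\alpha_k=2^{-a_0k},\qquad \beta_k=2^{b_0k},\qquad f_k\simeq2^{k(d-1-b_0)/2}.
$$
In case (II), pick $\gamma$ with $\sigma<2\gamma<1$, and set
$$
\alpha_k=1,\qquad \beta_k=4^kk^{-1-2\gamma},\qquad f_k\simeq k^{\gamma-1}.
$$
The sign $\simeq$ means that we round down to an integer power of $2$. In this way $f_{k+1}/f_k$ takes finitely many values. Let
$$
\kappa_k=2^{-k(d-2)}\beta_k,\qquad g_1=g_2=0,\qquad g_k=f_3+\dots+f_k .
$$
In both cases $2^kf_k\to\infty$, $g_k\to\infty$, $\sum_k2^{-k(d-1)}g_k<\infty$, and
$$
\sum_k2^{-k(d-3)}\alpha_kf_k^2<\infty,\qquad
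\sum_k\frac1{\kappa_kf_k^2}<\infty,\qquad
\sum_k2^{-k}\kappa_kg_k^2=\infty. \tag{3.1}
$$
Indeed, in case (I) the three general terms are of order $2^{k(2-a_0-b_0)}$, $2^{-k}$ and $1$. In case (II) they are of order $k^{2\gamma-2}$, $2^{-k}k^3$ and $1/k$.

Assign to each axis-parallel line $L$ through $\mathbb Z^d$ a *depth* $K(L)\in\{2,3,\dots,\infty\}$. For $z\in\mathbb Z^d$, let $K(z)$ be the largest depth of a line through $z$. With $\mathbf 1=(1,\dots,1)$, define a graph with two kinds of bonds of *generation* $k$:

- for each integer $2\le k\le K(L)$, the segments into which $2^{-k}\mathbb Z^d$ cuts the line $L+2^{-k}\mathbf 1$;
- for $2\le k<K(z)$, the segment from $z+2^{-k}\mathbf 1$ to $z+2^{-k-1}\mathbf 1$.

The first kind will form the fibres, and the second the levers. The endpoints lying on $L+2^{-k}\mathbf 1$ are called nodes of generation $k$. Set
$$
\rho(x)=\inf_L\max\{\operatorname{dist}_\infty(x,L),\,2^{-K(L)}\},\qquad
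\Omega_k=\{2^{-k-1}<\rho\le2^{-k}\}.
$$
The function $\rho$ is $1$-Lipschitz, and $\Omega_k$ has measure at most $C2^{-k(d-1)}$ in each unit cell. A node of generation $k$ has at least $d-1$ coordinates equal to $2^{-k}$ modulo $1$. Since $d\ge3$, it follows that $\rho=2^{-k}$ at such a node.

**Lemma 1.** *There are $c\in(0,1/16)$, a smooth map $v:\{\rho>0\}\to\mathbb R^2$, and a domain $D_{ab}$ for each bond $ab$, with the following properties.*

*(i) If $a$ is a node of generation $k$, then $v(x)=2^kf_k(x_1-a_1,x_2-a_2)$ on $B_a=B(a,c2^{-k})$.*

*(ii) $|v|+2^{-k}|\nabla v|\le Cf_k$ on $\Omega_k$.*

*(iii) $D_{ab}$ is the union of $B_a$, $B_b$ and a thinner cylinder with axis $ab$. These domains have bounded overlap, and $\nabla v$ has rank two on their closures.*

*(iv) After translation, dilation by $2^k$ and division of $v$ by $f_k$, the pairs $(D_{ab},v|_{D_{ab}})$ belong to a finite list, independent of $K$.*

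*The construction commutes with integer translations of $K$.*

The proof is in Appendix A.1. Let $G$ be the continuous function on $(0,\frac12]$ which equals $g_k$ where $|2^kr-1|\le\frac18$ and is affine on the remaining intervals. For a small $\delta>0$, fixed in Section 6 independently of $K$ and $T$, put
$$
w(x)=v(x)+\delta\big(x_1,\,G(\rho(x))\big). \tag{3.2}
$$
Thus $|\nabla w|\le C2^kf_k$ on $\Omega_k$. Let $D=\bigcup D_{ab}$, and let $\alpha=\alpha_k$ and $\beta=\beta_k$ on $\Omega_k$. The medium is defined by the quadratic form
$$
A(x)\eta:\eta=\alpha(x)|\eta|^2+T\beta(x)\,1_D(x)\operatorname{dist}\big(\eta,\mathbb R\nabla w(x)\big)^2. \tag{3.3}
$$
By the bound on the measure of $\Omega_k$, the integrability conditions of Theorem 2 hold on each cell, uniformly in $K$. If all depths are finite, $\rho$ is locally bounded below, so $A$ and $A^{-1}$ are locally bounded.

The stiff term in (3.3) vanishes on $\nabla w$. By the first condition in (3.1), on every cell $Q_z=z+[0,1)^d$,
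$$
\int_{Q_z}A\nabla w:\nabla w\le C,\qquad \int_{Q_z}|w-\delta(x_1,0)|\le C. \tag{3.4}
$$
Note that $w\in W^{1,1}_{\rm loc}$ even for infinite depths, because $\alpha^{-1}$ is locally integrable and lines are removable.

### 3.2 Towards the proof of Theorem 2

On $D$, a field $u$ of finite energy is locally close to a multiple of $w$ plus a constant. The next proposition says that this multiple hardly varies along a deep line, and that it determines the macroscopic strain. Write
$$
E_z=\int_{Q_z\cap D}\beta\operatorname{dist}(\nabla u,\mathbb R\nabla w)^2,
$$
and let $Y(z)$ be the mean of $u^1$ on $B_{z+\mathbf 1/4}$.

**Proposition 1.** *There is a non-increasing function $\omega$, independent of the depths and of $T$, with $\omega(n)\to0=\omega(\infty)$, and to each $u$ of finite energy on $Q_z$ one can associate a number $t(z)$, so that the following holds. If $z'=z+e_i$, if $L$ is the line through $z$ and $z'$, and if $u$ has finite energy on the interior of $Q_z\cup Q_{z'}$, then*
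$$
|t(z)-t(z')|^2\le\omega(K(L))\,(E_z+E_{z'}), \tag{3.5}
$$
*and, when $i=1$,*
$$
|Y(z')-Y(z)-\delta t(z)|^2\le C(E_z+E_{z'}). \tag{3.6}
$$
*If $u=u_*$ on $Q_z$, then $|t(z)|\le\omega(K(z))$.*

This proposition is proved in Section 6.

*Proof of Theorem 2.* Choose increasing integers $K_j\ge j+2$ such that $\omega(K_j)\le2^{-4dj}$. Let $Z_0\supset Z_1\supset\cdots$ be random translates of the lattices $2^j\mathbb Z^d$, distributed according to the Haar measure on $\varprojlim\mathbb R^d/2^j\mathbb Z^d$. Translations act ergodically on this group, because their image is dense. Randomly shifted hierarchies of this kind are used for scalar conductances in [1].

Carry out the construction of Section 3.1 on $Z_0$. Give the line $L$ the depth $K_j$, where $j$ is the largest integer such that $L$ meets $Z_j$. Almost surely all depths are finite, and the field $A$ is stationary and ergodic. For the periodic example, take $K\equiv\infty$ instead. In both cases,
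$$
\omega(K(L))\le2^{-4dj}\quad\text{if $L$ meets }Z_j. \tag{3.7}
$$

Assertion (a) follows from (3.4), with $u_\varepsilon=\delta^{-1}\varepsilon w(\cdot/\varepsilon)$. The constant $C_0$ does not depend on $T$.

For (b) and (c), we may pass to a subsequence and suppose that $F_\varepsilon(u_\varepsilon)$ has a finite limit $\mathcal F$. Apply Proposition 1 to $u_\varepsilon(\varepsilon\,\cdot)/\varepsilon$. The sum $\mathcal E$ of the $E_z$ over the cells contained in $U/\varepsilon$ satisfies
$$
\mathcal E\le\varepsilon^{-d}F_\varepsilon(u_\varepsilon)/T.
$$
Call $y+[0,2^j)^d$, with $y\in Z_j$, the $j$-block with root $y$. For $z\in Z_0$, let $z_j$ be the root of the $j$-block containing $z$. Choose $J$ with $2^J$ comparable to $\varepsilon^{-1/2}$. Let $I_\varepsilon$ be the set of points of $Z_0$ whose $J$-block lies in $U/\varepsilon$. These blocks form a box which, after rescaling, exhausts $U$ as $\varepsilon\to0$.

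The points $z_j$ and $z_{j+1}$ are joined, inside their $(j+1)$-block, by at most $d2^j$ unit edges lying on lines which meet $Z_j$. By (3.5), (3.7) and the Cauchy–Schwarz inequality,
$$
\sum_{z\in I_\varepsilon}|t(z_j)-t(z_{j+1})|^2\le C\,2^{jd}\,2^j\,2^{-4dj}\,\mathcal E,\qquad 0\le j<J.
$$
The square roots of these bounds are summable in $j$. Hence
$$
\sum_{z\in I_\varepsilon}|t(z)-t(z_J)|^2\le C\mathcal E .
$$
Any two roots of $J$-blocks in $I_\varepsilon$ are joined by at most $d/\varepsilon$ edges on lines which meet $Z_J$. The squared difference of their values of $t$ is at most $C\varepsilon^{2d-1}\mathcal E=O(\varepsilon^{d-1})$. Let $t_\varepsilon$ be one of these values. Using (3.6), we obtain
$$
\varepsilon^d\sum_{z,\,z+e_1\in I_\varepsilon}|Y(z+e_1)-Y(z)-\delta t_\varepsilon|^2\le\frac{C\mathcal F}{T}+o(1). \tag{3.8}
$$

Suppose that $u_\varepsilon\to u$ in $L^1$. The step function equal to $\varepsilon Y(z)$ on $\varepsilon Q_z$ converges to $u^1$ in $L^1_{\rm loc}(U)$, because the averaging balls fill a fixed fraction of each cell. Its difference quotient, which takes the values $Y(z+e_1)-Y(z)$, therefore converges to $\partial_1u^1$ in distributions. By (3.8), the sequence $t_\varepsilon$ is bounded. Each of its cluster points $t_*$ satisfies
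$$
\int_U|\partial_1u^1-\delta t_*|^2\le C\mathcal F/T. \tag{3.9}
$$
This proves (b) for $T\ge CM$.

For (c), extend $u_\varepsilon$ by $u_*$ to a larger cube. The energies remain bounded. A subsequence therefore converges in $L^1$ to some $u$, which belongs to $H^1$ by (5.3) below. Hence $\int_U\partial_1u^1=1$.

Follow an axis-parallel line from the root defining $t_\varepsilon$ to the first cell $Q_z$ lying outside $U/\varepsilon$. The last assertion of Proposition 1 and (3.7) give $t(z)\to0$. Summing (3.5) along the line, as above, gives $t_\varepsilon-t(z)\to0$. Thus $t_*=0$, and (3.9) yields $\mathcal F\ge T/C\ge M$. ∎

## 4 Application to three-dimensional elasticity

Let $e(u)$ denote the symmetric gradient. By Theorem 1, a periodic elasticity tensor $\mathbb C\ge I$ of class $L\log L$ in $\mathbb R^3$ homogenizes. In particular, the energy per unit volume of a large cube with affine boundary displacement converges to the value of the cell formula. The logarithm cannot be weakened to a smaller power, even for a composite with parallel fibres.

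**Theorem 3.** *Let $\sigma\in(0,1)$ and $\xi=\operatorname{diag}(1,1,0)$. There are $c_0>0$ and a $\mathbb Z^3$-periodic elasticity tensor $\mathbb C\ge I$, independent of $x_3$, with $|\mathbb C|\log^\sigma(e+|\mathbb C|)\in L^1_{\rm loc}$, such that*
$$
\bar{\mathbb C}\xi:\xi\le2+c_0,\qquad
\frac1{|U|}\int_U\mathbb Ce(u):e(u)\ge2+2c_0
$$
*for every cube $U=(-\frac12,N-\frac12)^3$, $N\in\mathbb N$, and every $u\in\xi x+H^1_0(U)^3$.*

*Proof.* Use polar coordinates $(r,\varphi)$ in $(-\frac12,\frac12)^2$, with radial unit vector $n$. Put $\ell=\log(1/r)$ and $r_0=\frac14$. Choose $\gamma$ with $\sigma<2\gamma<1$, and a smooth cut-off $\chi(r)$ equal to $1$ for $r\le r_0$ and to $0$ for $r\ge\frac13$. Set
$$
w=\xi x+\delta\chi(r)\big(\gamma\ell^{\gamma-1}n+\ell^\gamma e_3\big),\qquad
\beta=r^{-2}\ell^{-1-2\gamma}\,1_{\{r<r_0\}},
$$
and, for symmetric matrices $\eta$,
$$
\mathbb C\eta:\eta=|\eta|^2+T\beta\operatorname{dist}(\eta,\mathbb Re(w))^2 .
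$$
Extend $w-\xi x$ and $\mathbb C$ periodically. The integrability of $\mathbb C$ follows from $\sigma<2\gamma$, and $w\in H^1_{\rm loc}$ because $2\gamma<1$. Testing the cell formula with $w$ gives $\bar{\mathbb C}\xi:\xi\le2+C\delta^2$ for every $T$.

Let $u\in\xi x+H^1_0(U)^3$ have finite energy, and let $\bar u$ be its average in $x_3$. Since $e_{33}(w)=0$, the energy controls $\int\beta|\partial_3u^3|^2$. As $u^3$ vanishes on the horizontal faces,
$$
\int\beta\,|\bar u^3|^2\,dx_1dx_2<\infty. \tag{4.1}
$$
The boundary condition also shows that $e(\bar u)$ is the average of $e(u)$. By Jensen's inequality, it is enough to bound the energy of $\bar u$ from below.

Fix one disc $\{r<r_0\}$, and write there $e(\bar u)=t\,e(w)+S$, with $S$ orthogonal to $e(w)$. Let $E=\int\beta|S|^2$. Denote by $R$, $H$, $\bar t$ and $s^2$ the means of $\bar u\cdot n$, $\bar u^3$, $t$ and $|S|^2$ on the circle of radius $r$. Put $f=r+\delta\gamma\ell^{\gamma-1}$ and $g=\delta\ell^\gamma$. Averaging the $rr$, $\varphi\varphi$ and $r3$ components gives
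$$
R'=\bar tf'+O(s),\qquad R/r=\bar tf/r+O(s),\qquad H'=\bar tg'+O(s).
$$
Since $r|f'|+r|g'|\le Cf$, eliminating $\bar t$ yields
$$
(R/f)'=O(s/f),\qquad H'=g'R/f+O(s).
$$
Moreover,
$$
\int_0^{r_0}\frac sf\,dr\le CE^{1/2}\Big(\int_0^{r_0}\frac{dr}{r\beta f^2}\Big)^{1/2}\le C_\delta E^{1/2}.
$$
Hence $R/f$ has a limit $\theta$ as $r\to0$. Since $g$ tends monotonically to infinity and $s$ is integrable, $H/g\to\theta$ as well. But $\int_0^{r_0}\beta g^2r\,dr=\infty$, so (4.1) forces $\theta=0$. Consequently $|R(r_0)|\le C_\delta E^{1/2}$.

By the divergence theorem, $|R(r_0)-r_0|\le C\|e(\bar u)-\xi\|_{L^2(r<r_0)}$. For $T\ge C_\delta^2$, we deduce that
$$
\int_{r<r_0}|e(\bar u)-\xi|^2+TE\ge2c_0,
$$
where $c_0>0$ is an absolute constant. The mean of $e(\bar u)-\xi$ over the cross-section of $U$ is zero. Summing over the discs, we find that the energy per unit volume is at least $|\xi|^2+2c_0$. It remains to choose $\delta$ with $C\delta^2\le c_0$, and then $T$. ∎

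## 5 Proof of the homogenization theorem

If $p=q=\infty$, we replace $p$ by $d$. Thus at least one exponent is finite. Let $B$ be the unit ball. The argument has four steps.

*First step: correctors.* The mean energy controls the $L^1(\mathbb P)$ norm, because $\mathbb E\mu^{-1}<\infty$. So $\mathcal V$ is a Hilbert space, and (1.2) has a unique minimizer $\Psi_\xi$, linear in $\xi$. Almost surely,
$$
\int A(\xi+\Psi_\xi):\nabla\phi=0 \tag{5.1}
$$
for every compactly supported $\phi\in W^{1,1}$ of finite energy.

To see this, fix an integer $R$. Let $\nabla\phi_R$ be the projection of $\xi+\Psi_\xi$, for the energy on $B_R$, onto the gradients of finite energy elements of $W^{1,1}_0(B_R)^m$. It depends measurably on the medium, by uniqueness and the measurable selection theorem. Construct the same projection on each ball $y+B_R$, extend it by zero, and integrate in $y\in\mathbb R^d$. The resulting field belongs to $\mathcal V$. Testing (1.2) against it gives $\mathbb E\int_{B_R}A\nabla\phi_R:\nabla\phi_R=0$, which proves (5.1).

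Let $\mathcal X$ be the following countable family of integrable stationary fields:

- $\Lambda$, $\mu^{-1}$, the entries of $\Psi_\xi$, and $A(\xi+\Psi_\xi):(\xi'+\Psi_{\xi'})$, for $\xi,\xi'$ in a basis;
- the tails $X1_{\{X>n\}}$, $n=0,1,\dots$, where $X$ is $\Lambda^p$ if $p<\infty$, $\mu^{-q}$ if $q<\infty$, and also $\Lambda\log(e+\Lambda)$ in the exceptional case.

Call a sequence of balls $B(y_k,R_k)$ *typical* if $X(y_k+R_k\,\cdot)\to\mathbb EX$ weakly-$*$ as measures on $\bar B$, for all $X\in\mathcal X$. By the ergodic theorem, almost surely $X(\cdot/\varepsilon)\rightharpoonup\mathbb EX$ in $L^1_{\rm loc}$ for all these fields. Thus $B(x/\varepsilon,r/\varepsilon)$ is typical as $\varepsilon\to0$, for all $x$ and $r$. Along a typical sequence we write $A_k=A(y_k+R_k\,\cdot)$, and similarly $\Lambda_k$ and $\mu_k$. The fields whose tails belong to $\mathcal X$ are then equi-integrable on $B$.

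*Second step: cut-off functions.* Let $v_k\to0$ in $L^1(B)^m$, with $\int_BA_k\nabla v_k:\nabla v_k$ bounded, and let $0<r_1<r_2<1$. We claim that there are Lipschitz functions $0\le\eta_k\le1$, equal to $1$ on $B_{r_1}$ and to $0$ outside $B_{r_2}$, such that
$$
\int_B\Lambda_k|v_k|^2|\nabla\eta_k|^2\to0. \tag{5.2}
$$
It suffices to show that $h_k(r)=\int_{S_r}\Lambda_k|v_k|^2$ tends to zero in measure on $(r_1,r_2)$, where $S_r=\partial B_r$. Indeed, there are then sets $J_k$ of measure at least $(r_2-r_1)/2$ with $\sup_{J_k}h_k\to0$. We take $\eta_k$ radial, with derivative $-1_{J_k}/|J_k|$.

Put $s=2q/(q+1)$, with $s=2$ if $q=\infty$. Hölder's inequality gives
$$
\|\nabla v_k\|^2_{L^s(N)}\le C\|\mu_k^{-1}\|_{L^q(N)}\quad\text{for measurable }N\subset B.
$$
Fix $\tau>0$ and let $N_k=\{|v_k|>\tau\}$, so that $|N_k|\to0$. Outside the exceptional case, (2.1) gives the Sobolev embedding $W^{1,s}(S_r)\subset L^{2p'}(S_r)$. Applying it to $(|v_k|-\tau)_+$, we obtain for almost every $r$
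$$
h_k(r)\le2\tau^2\int_{S_r}\Lambda_k+C\|\Lambda_k1_{N_k}\|_{L^p(S_r)}\Big(\|1_{N_k}\nabla v_k\|_{L^s(S_r)}+\|v_k\|_{L^1(S_r)}\Big)^2.
$$
Both factors of the last term are bounded in measure, as functions of $r$. By equi-integrability, the first tends to zero in measure if $p<\infty$, and the second does if $q<\infty$. The integral in $r$ of the first term is $O(\tau^2)$. As $\tau$ is arbitrary, $h_k\to0$ in measure.

In the exceptional case, Trudinger's inequality [16] and Hölder's inequality in Orlicz spaces give
$$
\int_{S_r}|X|\,\phi^2\le C\|X\|_{L\log L(S_r)}\|\phi\|_{H^1(S_r)}^2 .
$$
The same argument applies with $L\log L$ in place of $L^p$.

*Third step: affine limits.* Let $\ell_k$ have mean zero on $B$ and gradient $\xi+\Psi_\xi(y_k+R_k\,\cdot)$. By Rellich's theorem, $\ell_k\to\xi x$ in $L^1(B)^m$. Suppose that $u_k\to\xi x$ in $L^1(B)^m$ with bounded energy, and apply the second step to $v_k=u_k-\ell_k$. Testing (5.1) with $\eta_kv_k$ and using (5.2), we find
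$$
\int\eta_kA_k\nabla\ell_k:\nabla v_k=-\int A_k\nabla\ell_k:(v_k\otimes\nabla\eta_k)\to0 .
$$
Expand $\int\eta_kA_k\nabla u_k:\nabla u_k$, discard the term quadratic in $v_k$, and let $r_1\to1$. This yields
$$
\liminf\int_BA_k\nabla u_k:\nabla u_k\ge|B|\,\bar A\xi:\xi .
$$
Next apply the second step to $v_k=\ell_k-\xi x$. The upper limit of the energies of $\xi x+\eta_kv_k$ is at most $|B|\bar A\xi:\xi+C|\xi|^2(1-r_1)$. By a diagonal choice, the lower bound is attained by a sequence equal to $\xi x$ near $\partial B$.

*Fourth step: general limits.* Sequences of bounded energy have gradients bounded in $L^1$. If such a sequence $u_\varepsilon$ converges to $u$ in $L^1$, then for smooth compactly supported $\Phi$,
$$
\Big|\int u\cdot\operatorname{div}\Phi\Big|^2\le\limsup F_\varepsilon(u_\varepsilon)\int\mu(x/\varepsilon)^{-1}|\Phi|^2\le C\|\Phi\|_{L^2}^2. \tag{5.3}
$$
Thus $u\in H^1$. This uses only $\mathbb E\mu^{-1}<\infty$. A Lipschitz Dirichlet datum passes to the limit, as one sees by extending $u_\varepsilon$ outside $U$.

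Along a subsequence, the energy densities converge to a measure $\nu$. We use the blow-up method of [10]. At almost every $x_0$, the function $u$ is differentiable in the $L^1$ sense and $\nu$ has a finite density. Choose $r_k\to0$ with $\nu(\partial B(x_0,r_k))=0$. Then choose $\varepsilon_k$ so small that the balls $B(x_0/\varepsilon_k,r_k/\varepsilon_k)$ are typical, that
$$
r_k^{-1}\big(u_{\varepsilon_k}(x_0+r_kx)-u(x_0)\big)\to\nabla u(x_0)x\quad\text{in }L^1(B)^m,
$$
and that the mean energies of these functions converge to the density of $\nu$ at $x_0$. The third step gives $d\nu/dx\ge\bar A\nabla u:\nabla u$. This is the $\Gamma$-liminf inequality.

Suppose now that $u$ is Lipschitz, and affine on each of finitely many disjoint balls with union $V\subset U$. Modifying $u$ in these balls as in the third step, we obtain a sequence with the same boundary values and with limiting energy at most
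$$
\int_V\bar A\nabla u:\nabla u+\mathbb E\Lambda\int_{U\setminus V}|\nabla u|^2 .
$$
Every element of $H^1(U)^m$ is a strong limit of such functions with $|U\setminus V|\to0$, and a Lipschitz trace can be preserved. The $\Gamma$-limsup inequality follows.

For elasticity tensors with $q=\infty$, we work with $H^1$ displacements and square integrable fields $\Psi$. The bounds on full gradients used above then follow from Korn's inequality, and from its stationary form $\mathbb E|\Psi|^2\le2\mathbb E|\Psi^{\rm sym}|^2$ on $\mathcal V$. The rest of the proof is unchanged. ∎

## 6 Proof of Proposition 1

We use the following rigidity estimate, proved in Appendix A.2.

**Lemma 2.** *Let $\mathcal O$ be a bounded connected Lipschitz domain, and let $v\in C^\infty(\bar{\mathcal O})^2$ have a gradient of rank two on $\bar{\mathcal O}$. There are $\delta_0,C>0$ such that, if $\|\nabla(w-v)\|_{L^\infty}\le\delta_0$, then for all $u\in H^1(\mathcal O)^2$,*
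$$
\min_{t\in\mathbb R}\|\nabla(u-tw)\|_{L^2(\mathcal O)}\le C\|\operatorname{dist}(\nabla u,\mathbb R\nabla w)\|_{L^2(\mathcal O)} .
$$

After the rescaling in Lemma 1 (iv), the gradient of the second term of (3.2) is at most $C\delta$. We fix $\delta$ so small that Lemma 2 applies to every bond. Constants may now depend on $\delta$.

### 6.1 Estimates on one bond

For a node $a$ of generation $k$, the map $w$ is affine on $B_a$, with $w(a)=\delta(a_1,g_k)$ and $|\nabla w|$ comparable to $2^kf_k$. Let $y_a$ be the mean of $u$ on $B_a$, and let $t_a$ be the mean of $\nabla u:\nabla w/|\nabla w|^2$. For a bond $ab$ of generation $k$, set
$$
E_{ab}=\int_{D_{ab}}\beta\operatorname{dist}(\nabla u,\mathbb R\nabla w)^2 .
$$
On $D_{ab}$, $\beta$ is comparable to $\beta_k$. By Lemma 2, Poincaré's inequality and scaling, there are $t\in\mathbb R$ and $y\in\mathbb R^2$ such that
$$
f_k|t_a-t|+|y_a-tw(a)-y|\le C(E_{ab}/\kappa_k)^{1/2},
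$$
and likewise at $b$. Since $|w(b)-w(a)|\le Cf_k$, it follows that
$$
f_k|t_b-t_a|+\big|y_b-y_a-t_a(w(b)-w(a))\big|\le C(E_{ab}/\kappa_k)^{1/2}. \tag{6.1}
$$

### 6.2 Estimates along the levers

Put $E=E_z+E_{z'}$. Let $t_k$ and $h_k(z)$ be the values of $t_a$ and of the second component of $y_a$ at $a=z+2^{-k}\mathbf 1$. By (3.1),
$$
\tau_k=\Big(\sum_{j\ge k}\frac1{\kappa_jf_j^2}\Big)^{1/2}\to0 .
$$
Define $t(z)=t_{K(z)}$, or $t(z)=\lim t_k$ if $K(z)=\infty$. Summing (6.1) with the Cauchy–Schwarz inequality shows that this limit exists, and that
$$
|t_k-t(z)|\le C\tau_kE^{1/2}. \tag{6.2}
$$
If $u=u_*$ on $Q_z$, then $|t_k|\le C/(2^kf_k)\to0$. This gives the last assertion of the proposition.

The nodes $z+\mathbf 1/4$ and $z'+\mathbf 1/4$ are joined by four bonds of generation $2$. Applying (6.1) to them, together with (6.2), proves (3.6). It also proves (3.5) with a constant in place of $\omega$.

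Along the lever of generation $k$, the second component of $w$ increases by $\delta f_{k+1}$. By (6.1) and (6.2),
$$
|h_{k+1}(z)-h_k(z)-\delta f_{k+1}t(z)|\le C\tau_kf_kE^{1/2}.
$$
Therefore
$$
|h_k(z)-h_2(z)-\delta g_k\,t(z)|\le CE^{1/2}\sum_{j<k}\tau_jf_j . \tag{6.3}
$$
The levers thus amplify $t(z)$ by the unbounded factor $\delta g_k$. The same estimate holds at $z'$.

### 6.3 Estimates along the fibres

For $2\le k\le K(L)$, the nodes $z+2^{-k}\mathbf 1$ and $z'+2^{-k}\mathbf 1$ are joined by $2^k$ bonds of generation $k$. Let $\mathcal E_k$ be the sum of their energies $E_{ab}$. By bounded overlap, $\sum_k\mathcal E_k\le CE$. The second component of $w$ takes the same value at all their nodes, so (6.1) gives
$$
|h_k(z)-h_k(z')|\le C(2^k\mathcal E_k/\kappa_k)^{1/2}.
$$
Use this for generations $2$ and $k$, and subtract the estimates (6.3) at $z$ and $z'$. For $3\le k\le K(L)$ we obtain
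$$
|t(z)-t(z')|^2\le C\vartheta_k^2E+\frac{C\,\mathcal E_k}{2^{-k}\kappa_kg_k^2},\qquad
\vartheta_k=\frac1{g_k}\Big(1+\sum_{j<k}\tau_jf_j\Big).
$$
Here $\vartheta_k\to0$, because $\tau_j\to0$ and $g_k\to\infty$. Given an integer $3\le n\le K(L)$, multiply by $2^{-k}\kappa_kg_k^2$ and sum over $n\le k\le K(L)$, taking a limit of finite sums if $K(L)=\infty$. This yields
$$
|t(z)-t(z')|^2\le CE\Big[\sup_{k\ge n}\vartheta_k^2+\Big(\sum_{k=n}^{K(L)}2^{-k}\kappa_kg_k^2\Big)^{-1}\Big].
$$
By the last condition in (3.1), the infimum over $n$ of the bracket tends to zero as $K(L)\to\infty$, and vanishes if $K(L)=\infty$. This proves (3.5). ∎

## A Proofs of technical lemmas

### A.1 Proof of Lemma 1

Our graph is a subgraph of the periodic graph obtained for $K\equiv\infty$. In the latter, two bonds without a common node, of generations $k\le k'$, are at distance at least $2^{-k}/C$.

For two fibre bonds with $k<k'$, this holds because they share a transverse coordinate, as $d\ge3$. Its values modulo $1$ are $2^{-k}$ and $2^{-k'}$. All coordinates on a lever of generation $k$ lie in $[2^{-k-1},2^{-k}]$ modulo $1$, which settles the cases involving a lever with $k'\ge k+2$. In the remaining cases the bonds are disjoint segments of length at most $C2^{-k}$ with endpoints in $2^{-k-2}\mathbb Z^d$, and the bound follows by scaling. Moreover, bonds have only finitely many directions, and nodes have degree at most $2d+2$.

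Choose $c$ so small that the closed balls $2\bar B_a$ are disjoint and meet only the bonds issuing from $a$. Multiply the affine map in (i) by a rescaled fixed cut-off function, equal to $1$ on $\frac32B_a$ and supported in $2B_a$. Let $v_0$ be the sum of these maps over the nodes.

For a bond $ab$, let $\chi$ be a cut-off function equal to $1$ near the part of $ab$ outside $\frac32B_a\cup\frac32B_b$. Take its support so close to this part that it avoids $\bar B_a$, $\bar B_b$, the other doubled balls, the other bonds, and the supports chosen for them.

The $2\times d$ matrices of rank at most one form a set of dimension $d+1$. Hence the matrices $N$ for which $\nabla v_0(x)+N$ has rank at most one at some $x\in ab$ form a set of dimension at most $d+2<2d$. Pick a small $N$ outside this set, and add $\chi(x)N(x-a)$ to $v_0$. The gradient now has rank two on the part of the bond near which $\chi=1$. On the rest of the bond $v_0$ is affine of rank two, and the rank is preserved because $N$ is small. By continuity, it is also two on a sufficiently thin cylinder.

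After rescaling, these choices depend only on the direction of the bond and, for a lever, on $f_{k+1}/f_k$. We make them once for each of the finitely many types. Properties (i), (iii) and (iv) follow. So does (ii), since $\rho$ is comparable to $2^{-k}$ near a bond of generation $k$. ∎

### A.2 Proof of Lemma 2

Suppose first that $w=v$. Write $\nabla u=t\nabla v+S$, with $t\in L^2(\mathcal O)$ and $S$ orthogonal to $\nabla v$. Taking the curl of each row gives
$$
\nabla t\wedge\nabla v^i=-\operatorname{curl}S^i,\qquad i=1,2 .
$$
The vectors $\nabla v^1$ and $\nabla v^2$ are independent. The linear map $\zeta\mapsto(\zeta\wedge\nabla v^1,\zeta\wedge\nabla v^2)$ is therefore injective, and has a left inverse which is smooth on $\bar{\mathcal O}$. Thus $\|\nabla t\|_{H^{-1}}\le C\|S\|_{L^2}$. Nečas' inequality [13] states that $\|t-\bar t\|_{L^2}\le C\|\nabla t\|_{H^{-1}}$, where $\bar t$ is the mean of $t$. It gives $\|\nabla(u-\bar tv)\|_{L^2}\le C\|S\|_{L^2}$.

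In general, both sides of the inequality are unchanged when a multiple of $w$ is added to $u$. We may thus assume that the minimum is attained at $t=0$. Pointwise,
$$
\operatorname{dist}(\nabla u,\mathbb R\nabla v)\le\operatorname{dist}(\nabla u,\mathbb R\nabla w)+C\delta_0|\nabla u| .
$$
The number $\bar t$ found above satisfies $|\bar t|\le C\|\nabla u\|_{L^2}$. Hence
$$
\|\nabla u\|_{L^2}\le\|\nabla(u-\bar tw)\|_{L^2}\le C\|\operatorname{dist}(\nabla u,\mathbb R\nabla w)\|_{L^2}+C\delta_0\|\nabla u\|_{L^2}.
$$
The last term is absorbed when $\delta_0$ is small. ∎
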